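\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Riemann--Hilbert Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\JT}{\mathrm{JT}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
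\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Cum}{Cum}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\Res}{Res}

\title{Unitary ensembles with an edge point of infinite order,\\ the Korteweg--de Vries hierarchy and Jackiw--Teitelboim gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct the determinantal point processes arising at the edge of unitary random matrix ensembles with infinitely many coupling constants. They are universal limits, their multiplicative statistics solve the whole KdV hierarchy, and they satisfy a convergent string equation of infinite order. For the density $\sinh(2\pi\sqrt E)$ this gives a probability law for the energy levels of Jackiw--Teitelboim gravity. Its cumulants are asymptotic to the generating series of Weil--Petersson volumes if and only if a hard wall is placed before an explicit threshold, and the wall cannot be removed.
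\end{abstract}

\tableofcontents

\section{Introduction and statement of the results}

When the limiting density of a unitary ensemble vanishes at an edge like the power $2k+1/2$, the local statistics are described by a determinantal point process attached to the Painlev\'e I hierarchy. For $k=0$ this is the Airy process. The case $k=1$ is due to Claeys and Vanlessen \cite{CV06,CV07}, and the kernels for general $k$ can be found in \cite{CIK,Cl}. Building on \cite{CCR}, Cafasso and Pinheiro \cite{CP} proved that for $k=1$ the multiplicative statistics solve three equations of the KdV hierarchy. These models come from physics \cite{BMP}, where their purpose was to turn the divergent genus expansion of two-dimensional gravity into a well-defined theory. Each of them has finitely many coupling constants, which are the KdV times; see also \cite{BC}.

Jackiw--Teitelboim (JT) gravity has infinitely many. Saad, Shenker and Stanford \cite{SSS} found that its genus expansion, built from Mirzakhani's Weil--Petersson volumes \cite{Mi}, is the formal expansion of a matrix integral with density of states proportional to $\sinh(2\pi\sqrt E)$. The corresponding formal KdV solution is described in \cite{OS}. It was noticed in \cite{SSS} that the effective potential is unbounded below, and a complex contour was suggested for the eigenvalues, at the price of positivity. Johnson \cite{J1,J2,J3} proposed to keep them real and to insert a hard wall. His model is specified by a differential equation of infinite order, of a type introduced in \cite{DJM}, and it has been studied by truncation and numerics; see \cite{JR,AS} for recent accounts. To our knowledge it has not been proved that this equation has a solution, that a random spectrum lies behind it, or that such a spectrum reproduces the volumes. We prove these three statements for a general class of densities, and we determine exactly where the wall may be put.

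As in \cite{CP}, our configurations have a largest particle, so the energy is $E=-z$. Given an entire function $h$, we set, with principal branches,
\[
\theta(z):=\int_0^z\frac{h(s)}{\sqrt s}\,\dd s,\qquad \rho(E):=-\frac{h(-E)}{\pi\sqrt E},\qquad \Omega:=\{z:\re z<0,\ |\im z|\le1\}.
\]
Here $\rho$ plays the role of the density of states and $2\theta$ that of the effective potential.

\begin{assumption}\label{ass}\hfill
\begin{enumerate}
\item The function $h$ is entire of order less than one, and real on $\R$.
\item As $z\to\infty$ in $\Omega$, we have $\arg(-h(z))\to0$ and $|z|^{-p}|h(z)|\to\infty$ for every $p$.
\item The weight $w:\R\to[0,\infty)$ is bounded and measurable, equal to $1$ near $-\infty$ and to $0$ near $+\infty$.
\end{enumerate}
\end{assumption}

The main example of a weight is the hard wall $w_a:=\mathbf 1_{(-\infty,a]}$. The conditions on $h$ hold for every infinite product
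\begin{equation}\label{product}
h(z)=cz\prod_{j\ge1}(1-z/z_j),\qquad c,z_j>0,\qquad \sum_j z_j^{-\alpha}<\infty\ \text{ for some }\alpha<1,
\end{equation}
since $|\arg(-h(z))|\le E^{-1}+\sum_j(E+z_j)^{-1}$ when $z\in\Omega$ and $\re z=-E$. This covers the Virasoro minimal string \cite{CEMR}. JT gravity is the case $c=1/2$, $z_j=j^2/4$:
\[
h_\JT=\frac{\sqrt z\sin(2\pi\sqrt z)}{4\pi},\qquad \rho_\JT=\frac{\sinh(2\pi\sqrt E)}{4\pi^2},\qquad
\theta_\JT=\frac{\sin(2\pi\sqrt z)-2\pi\sqrt z\cos(2\pi\sqrt z)}{8\pi^3}.
\]
The Riemann--Hilbert problem \ref{RHP} below associates to $(h,w)$ two entire functions $\phi_1,\phi_2$ and a real number $u$. The kernel of interest is
\begin{equation}\label{kernel}
K(\lambda,\mu):=\frac{\phi_1(\mu)\phi_2(\lambda)-\phi_2(\mu)\phi_1(\lambda)}{2\pi\ii(\lambda-\mu)}.
\end{equation}

We now describe the matrix models. Let $V_n$ be real entire functions, let $L_n\to\infty$, and consider the unitary ensemble of size $N_n$ whose eigenvalues have density proportional to
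\begin{equation}\label{ensemble}
\prod_{i<j}(\xi_i-\xi_j)^2\prod_j w(\xi_j)\varpi_n(\xi_j)\e^{-V_n(\xi_j)},\qquad \xi_j>-L_n,\qquad \varpi_n(z):=(1+z/L_n)^{-1/2}.
\end{equation}
The double scaling is absorbed into $V_n$ and $L_n$, and the factor $\varpi_n$ only serves to simplify the distant endpoint. Taking the entire part of a Laurent series at infinity shows that there is a unique entire function $h_n$ with
\begin{equation}\label{hn}
\frac{h_n(z)\varpi_n(z)}{\sqrt z}=\frac{V_n'(z)}2-\frac{N_n}z+O(z^{-2}),\qquad z\to\infty.
\end{equation}
It encodes the signed equilibrium density of $V_n$ on $[-L_n,0]$. We require that, for some $c_0>0$ and $E_0\ge10$ independent of $n$,
\begin{equation}\label{unif}
|\arg(-h_n(z))|\le\pi/8,\qquad |h_n(z)|\ge c_0|z|\qquad\text{for }z\in\Omega,\ \re z\le-E_0.
\end{equation}

\begin{theorem}\label{thm1}
Let $h$ and $w$ satisfy Assumption \ref{ass}.
\begin{enumerate}
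\item The Riemann--Hilbert problem \ref{RHP} is uniquely solvable. With respect to $w(\lambda)\dd\lambda$, $K$ is the kernel of a determinantal point process $\X(h,w)$, whose particles form almost surely an infinite sequence $\xi_0>\xi_1>\cdots\to-\infty$.
\item If $h_n\to h$ locally uniformly and \eqref{unif} holds, the correlation kernels of \eqref{ensemble} converge locally uniformly to $K$, and the eigenvalues converge in law to $\X(h,w)$. Such sequences always exist, and for $h$ as in \eqref{product} the $V_n$ can be taken to be polynomials.
\end{enumerate}
\end{theorem}

\begin{remark}
The proof uses only \eqref{unif} for $h$. It therefore covers polynomial $h$, that is, edge points of finite order with a wall; the phase in \cite{CV07,CP} corresponds to a cubic $h$. It also shows that $K$ is continuous under locally uniform limits satisfying \eqref{unif}. For $p$ odd, the $(2,p)$ minimal string has $h=(4\pi)^{-1}\sqrt z\sin(p\arcsin(2\pi\sqrt z/p))$, a polynomial with nonzero roots $z_j\ge j^2/\pi^2$. Its process thus converges to the JT process as $p\to\infty$, a non-perturbative form of a proposal in \cite{SSS}.
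\end{remark}

Our second result concerns the multiplicative statistics
\[
Q_\sigma:=\E\Big[\prod_{j\ge0}\big(1-\sigma(\xi_j)\big)\Big],
\]
where $\sigma:\R\to[0,1]$ is measurable and decays exponentially at $-\infty$. We replace $\theta$ by $\theta+\sum_{k\ge0}\tau_{2k+1}z^{k+1/2}$, with any finite number of real times $\tau_{2k+1}$. Assumption \ref{ass} is preserved, and we write $\sum_kt_kz^k$ for the deformed function $h$.

\begin{definition}
With primes denoting $\tau_1$-derivatives, the Lenard polynomials $\mathcal R_{2k-1}[v]$ are defined by $\mathcal R_{-1}=1$ and by requiring the formal series $\mathcal G=\sum_{k\ge0}\mathcal R_{2k-1}z^{-k}$ to satisfy
\begin{equation}\label{lenard}
(z-2v)\mathcal G^2-\tfrac12\mathcal G\mathcal G''+\tfrac14(\mathcal G')^2=z.
\end{equation}
Thus $\mathcal R_1=v$ and $\mathcal R_3=\frac14v''+\frac32v^2$, which is the normalization of \cite{CP}.
\end{definition}

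\begin{theorem}\label{thm2}
Under Assumption \ref{ass}, $u$ and $Q_\sigma$ are smooth for all real values of the times, and $Q_\sigma>0$.
\begin{enumerate}
\item The functions $u_\sigma:=u+\partial_{\tau_1}\log Q_\sigma$ and $v_\sigma:=u_\sigma'$ solve the potential KdV and KdV hierarchies:
\begin{equation}\label{kdv}
\partial_{\tau_{2k+1}}u_\sigma=\mathcal R_{2k+1}[v_\sigma],\qquad \partial_{\tau_{2k+1}}v_\sigma=\mathcal R_{2k+1}[v_\sigma]',\qquad k\ge0.
\end{equation}
\item Let $w=w_a$ and $v:=u'$. The series $\mathcal S:=\sum_{k\ge0}t_k\mathcal R_{2k-1}[v]$ converges absolutely, its sum is smooth, and
\begin{equation}\label{string}
(a-2v)\mathcal S^2-\tfrac12\mathcal S\mathcal S''+\tfrac14(\mathcal S')^2=0.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
Take $h=h_\JT/\hbar$ with only $\tau_1$ switched on, and put $x=-\hbar\tau_1$, $U=-2v$. Then
\[
-2\hbar\mathcal S=x+\sum_{k\ge1}\frac{\pi^{2k-2}}{2\,k!\,(k-1)!}\,\big(U^k+\text{terms with derivatives}\big),
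\]
and \eqref{string} is Johnson's equation with a wall at energy $-a$. We do not discuss its other solutions. The law of the partition function
\[
Z(\beta):=\sum_{j\ge0}\e^{\beta\xi_j}
\]
is also governed by \eqref{kdv}, because $\E\,\e^{-sZ(\beta)}=Q_\sigma$ for $\sigma(z)=1-\exp(-s\e^{\beta z})$.
\end{remark}

We turn to the genus expansion, and assume in addition that
\begin{equation}\label{regular}
h(0)=0<h'(0),\qquad h<0\ \text{ on }(-\infty,0).
\end{equation}
Put $y(\kappa):=h(\kappa^2)/\kappa$ and $\omega_{0,2}:=(\kappa_1-\kappa_2)^{-2}$. The topological recursion \cite{EO1} defines, for $2g-2+m>0$,
\begin{equation}\label{TR}
\omega_{g,m}(\kappa,I):=\Res_{s=0}\frac{\dd s}{4y(s)(\kappa^2-s^2)}\Big[\omega_{g-1,m+1}(s,-s,I)+\sum_{\substack{g_1+g_2=g\\ J\sqcup J'=I}}\omega_{g_1,|J|+1}(s,J)\,\omega_{g_2,|J'|+1}(-s,J')\Big],
\end{equation}
where $I=\{\kappa_2,\dots,\kappa_m\}$ and $\omega_{0,1}:=0$. These are symmetric polynomials in the $\kappa_i^{-2}$, divisible by each of them. Hence $\omega_{g,m}=\int_{\R_+^m}V_{g,m}(b)\prod_ib_i\e^{-\kappa_ib_i}\dd b_i$ for some polynomials $V_{g,m}$. By a theorem of Eynard and Orantin \cite{EO2,Ey}, for $h=h_\JT$ these are the Weil--Petersson volumes of the moduli spaces of genus $g$ hyperbolic surfaces with geodesic boundaries of lengths $b_1,\dots,b_m$, with the convention $V_{1,1}=(b^2+4\pi^2)/48$. Following \cite{SSS}, we set
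\[
Z_{0,1}:=\int_0^\infty\rho(E)\e^{-\beta E}\dd E,\qquad Z_{0,2}:=\frac{\sqrt{\beta_1\beta_2}}{2\pi(\beta_1+\beta_2)},\qquad
Z_{g,m}:=\int_{\R_+^m}V_{g,m}(b)\prod_{i=1}^m\frac{b_i\,\e^{-b_i^2/4\beta_i}}{2\sqrt{\pi\beta_i}}\,\dd b_i.
\]

\begin{theorem}\label{thm3}
Let $h$ satisfy Assumption \ref{ass} and \eqref{regular}, and let $a_*\in(0,\infty]$ be the first positive zero of $\theta$. Consider $\X(h/\hbar,w_a)$ with $a>0$, as $\hbar\to0$.
\begin{enumerate}
\item If $a<a_*$, then for all $m\ge1$ and $\beta_1,\dots,\beta_m>0$ the joint cumulants have the asymptotic expansion
\begin{equation}\label{genus}
\Cum\big(Z(\beta_1),\dots,Z(\beta_m)\big)\sim\sum_{g\ge0}\hbar^{2g-2+m}Z_{g,m}(\beta_1,\dots,\beta_m).
\end{equation}
\item If $a\ge a_*$, then \eqref{genus} fails for $m=1$ and every $\beta_1>0$.
\item If $a<a_*$, then for $\beta>0$ and $t\in\R$ the spectral form factor has a ramp and a plateau:
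\[
\lim_{\hbar\to0}\hbar\Var Z(\beta+\ii t/\hbar)=\int_0^\infty\e^{-2\beta E}\min\Big\{\rho(E),\frac{|t|}{2\pi}\Big\}\dd E.
\]
\end{enumerate}
\end{theorem}

The last formula was predicted from random matrix universality; see \cite{SSS,SSYY}. Our final result decides, without any semiclassical limit, when the wall can be removed.

\begin{theorem}\label{thm4}
Let $h$ satisfy Assumption \ref{ass}.
\begin{enumerate}
\item If $\int_1^\infty\e^{-2\theta(z)}\dd z/z<\infty$, then $\X(h,w_a)$ converges in total variation as $a\to\infty$.
\item If the integral diverges, then $\xi_0\to+\infty$ in probability as $a\to\infty$. The same happens, as $n\to\infty$, to the largest eigenvalue in any sequence of ensembles as in Theorem \ref{thm1}(2) in which $w$ is replaced by weights equal to $1$ on $(-\infty,a_n]$, with $a_n\to\infty$.
\end{enumerate}
\end{theorem}

\begin{corollary}
For every $\hbar>0$ and $a>0$, the JT process $\X(h_\JT/\hbar,w_a)$ exists and is a limit of Hermitian matrix models with polynomial potentials. It reproduces the Weil--Petersson volumes to all orders in $\hbar$ if and only if
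\[
a<a_*=\frac{s_*^2}{4\pi^2}=0.5114\ldots,
\]
where $s_*$ is the first positive root of $\tan s=s$. With the time $\tau_1$ switched on, the wall can be removed if and only if $\tau_1\ge1/(4\pi^2\hbar)$. In particular it cannot be removed in JT gravity itself, for any $\hbar$.
\end{corollary}

\begin{proof}
Only the threshold in $\tau_1$ needs checking. With $\kappa=\sqrt z$, the phase is $\kappa\big(\tau_1-\cos(2\pi\kappa)/(4\pi^2\hbar)\big)+O(1)$. The integral in Theorem \ref{thm4} clearly converges above the threshold and diverges below it. At the threshold, the neighborhood of $\kappa=j$ contributes $O(j^{-3/2})$.
\end{proof}

\begin{remark}
For transcendental $h$ there is no finite system of Stokes sectors, and $\e^{\pm\theta}$ can grow doubly exponentially. We therefore use the sign of $\re\theta$ only in the half-strip $\Omega$. The tools we adapt are the vanishing lemma \cite{Zh,CV06}, the $\bar\partial$ method \cite{MM}, steepest descent \cite{DKMVZ,KMVV}, integrable operators \cite{IIKS,CCR,CP}, and the passage from determinantal formulas to loop equations \cite{BE}.
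\end{remark}

\section{The Riemann--Hilbert characterization of $K$}\label{sec2}

We write $e_{ij}$ for the matrix units, and $c,C$ for positive constants that may change from line to line. Let
\[
P(z):=\frac{z^{-\sigma_3/4}}{\sqrt2}\mat11{-1}1\e^{-\pi\ii\sigma_3/4},\qquad \Lambda(z):=\mat01z0.
\]
A direct computation gives
\begin{equation}\label{Pfacts}
P_+=P_-\mat01{-1}0\ \text{on }(-\infty,0),\qquad P\sigma_3P^{-1}=-\frac{\Lambda}{\sqrt z},\qquad P^{-1}\partial_zP=\frac{\ii}{4z}\mat0{-1}10.
\end{equation}

\begin{problem}\label{RHP}\hfill
\begin{enumerate}
\item $X$ is analytic in $\C\setminus\R$, with locally $L^2$ boundary values related by $X_+=X_-\mat1w01$.
\item As $z\to\infty$,
\[
X(z)=\Big(I+\frac{X^{(1)}}z+O(z^{-2})\Big)P(z)\e^{-\theta(z)\sigma_3}\times
\begin{cases}I,&z\notin\Omega,\\ I\pm e_{21},&z\in\Omega,\ \pm\im z>0.\end{cases}
\]
\end{enumerate}
\end{problem}

The first column of $X$ is entire. We define $\phi_j:=X_{j1}$ and $u:=-X^{(1)}_{12}$. Since $\det X\equiv1$,
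\begin{equation}\label{KX}
K(\lambda,\mu)=\frac{\big(X(\mu)^{-1}X(\lambda)\big)_{21}}{2\pi\ii(\lambda-\mu)}.
\end{equation}

\begin{lemma}\label{decay}
Let $h$ satisfy the bounds \eqref{unif}, let $L\in(E_0,\infty]$, and put $\theta_L(z):=\int_0^zh(s)s^{-1/2}(1+s/L)^{-1/2}\dd s$. For $E\ge E_0$ and $|\eta|\le1$,
\[
\re\theta_L(-E+\ii\eta)\le-c|\eta|\sqrt E-c(E-L)_+,
\]
where $c$ depends only on $c_0$. Under Assumption \ref{ass} and for $L=\infty$, one can replace $\sqrt E$ by any power of $E$ when $E$ is large.
\end{lemma}

\begin{proof}
By symmetry take $\eta\ge0$. We have
\[
\arg\theta_L'=\arg(-h)+(\pi-\arg\sqrt z)-\arg\sqrt{1+z/L},
\]
and the middle term lies in $[\pi/2,\pi/2+1/20]$. If $E\le L$, then $\arg\sqrt{1+z/L}\in[0,\pi/4]$, so $\im\theta_L'\ge c|\theta_L'|\ge c\sqrt E$. We integrate vertically from $-E$, where $\re\theta_L=0$. This also proves the last claim. If $E\ge L$, then $\arg\sqrt{1+z/L}\in[\pi/4,\pi/2]$, so $\re\theta_L'\ge c|\theta_L'|\ge c\sqrt L$, and we integrate horizontally from $-L+\ii\eta$.
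\end{proof}

We now turn the problem into a compact integral equation. Fix $r>E_0+2$ such that $w=1$ on $(-\infty,1-r]$ and $w=0$ on $[r-1,\infty)$. Let $\chi(z)$ vanish outside $\Omega$, and be in $\Omega$ a smooth function of $|\im z|$ which equals $1$ on $[0,1/2]$ and vanishes near $1$. Put
\[
\Pi_{\rm out}:=P\e^{-\theta\sigma_3}(I\pm\chi e_{21})\quad(\pm\im z>0),\qquad
\Pi_{\rm in}:=I+\frac{e_{12}}{2\pi\ii}\int_{-3r}^r\frac{w(s)\,\dd s}{s-z}.
\]
By \eqref{Pfacts} and $\theta_++\theta_-=0$, the matrix $\Pi_{\rm out}$ has the jump of $X$ for $|z|>r-1$. The matrix $\Pi_{\rm in}$ has it for $|z|<3r$. Hence $\Pi_{\rm out}\Pi_{\rm in}^{-1}$ is a smooth map from the annulus $r\le|z|\le2r$ to $SL_2(\C)$. This group is simply connected, so the map has a smooth extension $G$ to the disc $|z|\le2r$. We set $\Pi:=G\Pi_{\rm in}$ in this disc and $\Pi:=\Pi_{\rm out}$ outside.

The matrix $F:=-(\bar\partial\Pi)\Pi^{-1}$, defined off $\R$, extends smoothly to $\C$. For $|z|\ge2r$ it equals $\mp(\bar\partial\chi)\e^{2\theta}Pe_{21}P^{-1}$. By Lemma \ref{decay},
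\begin{equation}\label{Fbound}
F=O(\e^{-c|z|^{1/2}})\ \text{ under \eqref{unif}},\qquad F=O(\e^{-2|z|})\ \text{ under Assumption \ref{ass}}.
\end{equation}
On bounded continuous row vectors we consider the operator
\[
\mathcal C_Ff(z):=\frac1\pi\int_\C\frac{f(s)F(s)}{z-s}\,\dd A(s).
\]
Its norm is at most $C(\|F\|_{L^1}+\|F\|_{L^\infty})$. It is compact, because the image of the unit ball is uniformly H\"older continuous and uniformly $O(1/z)$.

\begin{proposition}\label{solv}
The operator $1-\mathcal C_F$ is invertible. If $R:=(1-\mathcal C_F)^{-1}I$, then $X=R\Pi$ is the unique solution of the Riemann--Hilbert problem \ref{RHP}.
\end{proposition}

\begin{proof}
Suppose $f=\mathcal C_Ff$, so that $\bar\partial f=fF$ and $f=O(1/z)$. Then $(f_1,f_2):=f\Pi$ is analytic off $\R$ and has the jump of $X$. Since $\re\theta\le0$ far out in $\Omega$,
\[
f_1=O(|z|^{-3/4}\e^{-\re\theta}),\qquad f_2=O(|z|^{-3/4}\e^{\re\theta}),\qquad z\to\infty.
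\]
The function $f_2(z)\overline{f_1(\bar z)}$ is thus $O(|z|^{-3/2})$, and its additive jump on $\R$ is $w|f_1|^2$. Cauchy's theorem gives $\int w|f_1|^2=0$. As $f_1$ is entire, $f_1\equiv0$.

Consequently $f_2$ is entire. It is bounded in $\Omega$, and it is $O(\e^{-c|z|^{1/2}})$ on the two horizontal sides of $\Omega$. The Phragm\'en--Lindel\"of principle, applied to $f_2(z)\e^{c'\sqrt{-z}}$ in the half-strip, gives $f_2(-E)=O(\e^{-c'\sqrt E})$. Now $b(\kappa):=f_2(\kappa^2)\e^{-\theta(\kappa^2)}$ is bounded and analytic for $\re\kappa>0$, and $|b(\ii s)|\le C\e^{-c'|s|}$ for real $s$. Hence $\int\log|b(\ii s)|(1+s^2)^{-1}\dd s=-\infty$, which forces $b\equiv0$. So $f=0$, and the Fredholm alternative gives invertibility.

The equation $\bar\partial R=RF$ says that $R\Pi$ is analytic off $\R$. By \eqref{Fbound}, $R$ has a complete asymptotic expansion in powers of $1/z$, uniformly in all directions. Replacing $\chi$ by the indicator function of $\Omega$ changes $R$ by terms decaying as in \eqref{Fbound}. Thus $X$ solves the problem. Uniqueness follows from Liouville's theorem.
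\end{proof}

We record three consequences of the construction.

\medskip\noindent\emph{Symmetry.} By uniqueness, $\overline{X(\bar z)}=\ii X(z)\sigma_3$. Hence $u$ and $K$ are real.

\medskip\noindent\emph{Derivatives at infinity.} Replacing $\chi$ by $0$ outside $\{z\in\Omega:|\im z|<1/2\}$, or by $1$ in $\Omega$, gives two analytic versions of $R$ for large $|z|$. Their domains overlap, and they differ from $R$ by terms bounded as in \eqref{Fbound}. By Cauchy's estimates, their expansions can be differentiated in $z$. From \eqref{Pfacts} and \eqref{KX} we get
\begin{align}
&\phi_j(\lambda)=O(|\lambda|^{1/4}),\qquad K(\lambda,\lambda)=\rho(-\lambda)+O(|\lambda|^{-1}),&&\lambda\to-\infty,\label{Kleft}\\
&K(\lambda,\lambda)=\frac{\e^{-2\theta(\lambda)}}{8\pi\lambda}\big(1+O(\lambda^{-1/2})\big),&&\lambda\to+\infty.\label{Kright}
\end{align}

\medskip\noindent\emph{Perturbations.} Suppose that a change of the data multiplies $\Pi_{\rm out}\Pi_{\rm in}^{-1}$ on the left by a matrix $H$ which is $C^1$-close to $I$ on the annulus. We then replace $G$ by $\exp(\psi\log H)G$, where the cutoff $\psi$ vanishes near $|z|\le r$ and equals $1$ for $|z|\ge3r/2$. In this way $F$ changes little in the disc. In particular, under Assumption \ref{ass}, $F$ depends smoothly on the times $\tau_{2k+1}$ in every polynomially weighted supremum norm. Hence $R$ is smooth in the times, and its expansion at infinity can be differentiated with respect to them.

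\section{The double scaling limit}\label{sec3}

\begin{proof}[Proof of Theorem \ref{thm1}]
We first show that suitable sequences exist. Take $h_n=h$, or a partial product of \eqref{product}; in both cases \eqref{unif} holds. For each $L_n$, equation \eqref{hn} defines $V_n'$, which is a polynomial if $h_n$ is, and the real number
\[
N_n=-\frac1\pi\int_0^{L_n}h_n(-E)\varpi_n(-E)\frac{\dd E}{\sqrt E}.
\]
This number is continuous in $L_n$ and tends to $+\infty$ with it. So we can choose $L_n\to\infty$ for which it is a positive integer.

Now take any sequence as in the theorem. Let $Y_n$ be the Fokas--Its--Kitaev matrix \cite{FIK} of the weight $\mu_n:=w\varpi_n\e^{-V_n}$ on $(-L_n,\infty)$. It has the jump $I+\mu_ne_{12}$, and $Y_n=(I+O(1/z))z^{N_n\sigma_3}$ at infinity. Put $X_n:=C_nY_n\e^{-V_n\sigma_3/2}$, with $C_n\in SL_2(\C)$ to be chosen. The eigenvalues are determinantal with respect to $w\varpi_n\dd\lambda$, and their kernel $K_n$ is given by \eqref{KX} with $X_n$ in place of $X$.

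Let $\theta_n$ be the function of Lemma \ref{decay} built from $h_n$ and $L_n$. By \eqref{hn},
\[
\theta_n=V_n/2-N_n\log z+\mathrm{const}+O(1/z).
\]
So $\e^{\theta_n}$ is analytic off $[-L_n,0]$, and $\theta_{n,+}+\theta_{n,-}=0$ on that interval. With $\zeta:=z/(1+z/L_n)$ we define
\[
P_n:=P(\zeta)\big(1+\sqrt{\zeta/L_n}\big)^{-\sigma_3/2},\qquad
\Pi_{{\rm out},n}:=P_n\e^{-\theta_n\sigma_3}\big(I\pm\chi\varpi_n^{-1}e_{21}\big).
\]
The matrix $P_n$ is analytic and invertible off $[-L_n,0]$, including at infinity. Since $1-\zeta/L_n=\varpi_n^2$, its jump is $\varpi_ne_{12}-\varpi_n^{-1}e_{21}$. Therefore $\Pi_{{\rm out},n}$ has the jump $I+\varpi_ne_{12}$ on $(-L_n,1-r)$. It has no jump on $(-\infty,-L_n)$, where $\pm\varpi_n^{-1}$ is analytic.

Define $\Pi_{{\rm in},n}$ with $w\varpi_n$ in place of $w$. On the annulus, $\Pi_{{\rm out},n}\Pi_{{\rm in},n}^{-1}$ converges in $C^1$ to $\Pi_{\rm out}\Pi_{\rm in}^{-1}$. We can therefore glue as in Section \ref{sec2}, and obtain $\Pi_n$ and $F_n$.

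The matrix $R_n:=X_n\Pi_n^{-1}$ has no jump. Near $-L_n$, both $X_n$ and $\Pi_n$ have a bounded first column and a second column which is $O(|z+L_n|^{-1/2})$. Hence $R_n=O(|z+L_n|^{-1/2})$, and this singularity is removable. By Lemma \ref{decay}, $R_n$ has a limit at infinity, and we choose $C_n$ to make it $I$. Thus $R_n=I+\mathcal C_{F_n}R_n$.

For $|z|\ge2r$ and $|\im z|\ge1/2$ we have $|z|/(1+|z|)\le|\zeta|\le|z|(1+2|z|)$. So $P_n^{\pm1}$ and $\varpi_n^{\pm1}$ are bounded there by a power of $|z|$, uniformly in $n$. Lemma \ref{decay} then gives $|F_n|\le C\e^{-c|z|^{1/2}}$. Since $F_n\to F$ locally uniformly, the convergence holds in $L^1\cap L^\infty$. By Proposition \ref{solv},
\begin{equation}\label{Rconv}
R_n\to R\quad\text{uniformly on }\C.
\end{equation}

The first column of $X_n$ therefore converges locally uniformly on $\C$, and so $K_n\to K$ locally uniformly. By \cite[Theorem 5]{So}, $K$ defines a determinantal process, which is the limit in law of the eigenvalues. This process is locally finite and lies in the support of $w$. It has infinitely many particles almost surely, because $\int K(\lambda,\lambda)w(\lambda)\dd\lambda=\infty$ by \eqref{Kleft}; see \cite[Theorem 4]{So}.
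\end{proof}

For two weights $w,\tilde w$ as in Assumption \ref{ass}, put
\[
D(w,\tilde w):=\det\big(1+K(\tilde w-w)\big),
\]
where $K$ is the kernel associated to $w$. The same determinant for finite $n$ is the ratio of the partition functions of \eqref{ensemble} with weights $\tilde w$ and $w$. Passing to the limit gives
\begin{equation}\label{cocycle}
D(w,\tilde w)\,D(\tilde w,\hat w)=D(w,\hat w),\qquad D(w,\tilde w)>0.
\end{equation}
Strict positivity follows by taking $\hat w=w$. If $\sigma$ vanishes near $-\infty$, then $Q_\sigma=D(w,(1-\sigma)w)$.

\section{Lax matrices, the KdV hierarchy and the string equation}

This section proves Theorem \ref{thm2}. Primes denote $\tau_1$-derivatives.

\subsection{The hierarchy for $u$}

The jump of $X$ does not depend on the times, so $B_k:=(\partial_{\tau_{2k+1}}X)X^{-1}$ is entire. By \eqref{Pfacts}, for $|z|\ge2r$,
\begin{equation}\label{Bk}
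B_k=(\partial_{\tau_{2k+1}}R)R^{-1}+z^kR\Lambda R^{-1}.
\end{equation}
Hence $B_k$ is a polynomial. With $\alpha:=X^{(1)}_{11}$,
\[
B_0=\mat{-u}1{z-2\alpha}u.
\]
Let $\mathcal G:=(R\Lambda R^{-1})_{12}=R_{11}^2-zR_{12}^2$. It has an expansion $\sum_{k\ge0}\mathcal G_kz^{-k}$, with $\mathcal G_0=1$ and $\mathcal G_1=2\alpha-u^2$. The coefficient of $1/z$ in the $(1,2)$ entry of \eqref{Bk} gives
\begin{equation}\label{flows}
\partial_{\tau_{2k+1}}u=\mathcal G_{k+1}.
\end{equation}
In particular $v:=u'=2\alpha-u^2$. The form of $B_0$ then shows that $X_{11}$ and $X_{12}$ solve
\begin{equation}\label{schr}
\psi''=(z-2v)\psi,
\end{equation}
with Wronskian $\det X=1$. If $p$ is the product of two solutions of \eqref{schr} with Wronskian $\mathsf w$, then
\begin{equation}\label{prod}
(p')^2-2pp''+4(z-2v)p^2=\mathsf w^2.
\end{equation}
For large positive $z$ we have $X_{11}X_{12}=\mathcal G/(2\sqrt z)$, so $\mathcal G$ satisfies \eqref{lenard}. Thus $\mathcal G_k=\mathcal R_{2k-1}[v]$, and \eqref{flows} proves \eqref{kdv} for $\sigma=0$ and every weight $w$.

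\subsection{Multiplicative statistics}

By \eqref{KX},
\begin{equation}\label{dK}
\partial_{\tau_{2k+1}}K(\lambda,\mu)=\frac1{2\pi\ii}\Big(X(\mu)^{-1}\frac{B_k(\lambda)-B_k(\mu)}{\lambda-\mu}X(\lambda)\Big)_{21},\qquad
K'(\lambda,\mu)=\frac{\phi_1(\lambda)\phi_1(\mu)}{2\pi\ii}.
\end{equation}
Suppose first that $\sigma$ vanishes near $-\infty$. Let $\tilde X,\tilde\phi,\tilde u$ correspond to the weight $\tilde w:=(1-\sigma)w$, and put $\Delta:=\tilde w-w$. Regard $\phi$ and $\tilde\phi$ as column vectors. Computing the jump of $\tilde XX^{-1}$, we find
\[
\tilde X(z)X(z)^{-1}=I+\frac1{2\pi\ii}\int\frac{\Delta(s)\,\tilde\phi(s)\,\big({-\phi_2(s)},\ \phi_1(s)\big)}{s-z}\,\dd s.
\]
Applying this to $\phi(z)$ gives $(1+K\Delta)\tilde\phi=\phi$. Expanding at infinity gives $\tilde u-u=(2\pi\ii)^{-1}\int\Delta\tilde\phi_1\phi_1$. The operator $1+K\Delta$ is invertible by \eqref{cocycle}. Jacobi's formula and \eqref{dK} therefore yield
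\[
(\log Q_\sigma)'=\frac1{2\pi\ii}\int\Delta\,\phi_1\,(1+K\Delta)^{-1}\phi_1=\tilde u-u.
\]
So $u_\sigma=\tilde u$, which solves the hierarchy.

For general $\sigma$, the operator with kernel $\sqrt{\sigma w}\,K\sqrt{\sigma w}$ is non-negative. It is trace class by \eqref{Kleft}, since $h$ has order less than one. By \eqref{dK}, each of its time derivatives is a finite sum of rank one operators, built from the square integrable functions $\lambda^p\phi_j\sqrt{\sigma w}$ with smooth coefficients. Hence $Q_\sigma$ is smooth. It is the locally uniform limit, with all derivatives, of the statistics of $\sigma\mathbf 1_{[-T,\infty)}$ as $T\to\infty$.

Finally, choose $T$ with $\sigma\le1/2$ on $(-\infty,-T)$. By \eqref{cocycle}, with positive probability there is no particle in $[-T,\infty)$. Also $\sum_j\sigma(\xi_j)<\infty$ almost surely. Therefore $Q_\sigma>0$, and \eqref{kdv} passes to the limit.

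\subsection{The string equation}

The function $\mathcal G$ is continuous on $\C$ and tends to $1$ at infinity. By \eqref{Fbound}, $\bar\partial\mathcal G=O(\e^{-3|z|/2})$. The Cauchy--Green formula gives
\begin{equation}\label{moments}
\mathcal R_{2k-1}[v]=\frac1\pi\int_\C s^{k-1}\,\bar\partial\mathcal G(s)\,\dd A(s)=O(k!),\qquad k\ge1.
\end{equation}
Since $h$ has order less than one, $\sum_k|t_k|\,k!<\infty$. So the series $\mathcal S$ converges absolutely.

Let $w=w_a$. Near $a$, $X$ is an analytic matrix times $I+(2\pi\ii)^{-1}\log(z-a)\,e_{12}$. Hence $A:=(\partial_zX)X^{-1}$ is meromorphic, its only singularity is a simple pole at $a$, and $\Res_aA_{12}=\phi_1(a)^2/(2\pi\ii)$. Using the two analytic versions of $R$, we have, uniformly as $z\to\infty$,
\[
A_{12}(z)=\frac{h(z)}z\,\mathcal G(z)+O(z^{-2}).
\]
Here the passage from either version to $R$ costs only $O(|h|\e^{-|z|})$. We integrate over a large circle and apply Stokes' formula and \eqref{moments}:
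\[
\frac{\phi_1(a)^2}{2\pi\ii}=t_0+\frac1\pi\int_\C\frac{h(s)-t_0}s\,\bar\partial\mathcal G(s)\,\dd A(s)=\mathcal S.
\]
Thus $\mathcal S$ is a multiple of the square of a solution of \eqref{schr} with $z=a$. Equation \eqref{prod} with $\mathsf w=0$ is \eqref{string}. \qed

\section{The semiclassical regime}

In this section $h$ satisfies \eqref{regular}, $0<a<a_*$, and $X$ is the solution for $(h/\hbar,w_a)$. The functions $\theta,\rho,y$ are those of $h$. We write $\kappa=\sqrt z$ and $\kappa_i=\sqrt{z_i}$.

\subsection{Local and global parametrices}

Choose $\epsilon<a/10$ so small that $f:=(3\theta/2)^{2/3}$ is conformal in $|z|<10\epsilon$. We open a lens around $(-\infty,0)$. In $|z|<\epsilon$ its lips are the curves $\arg f=\pm2\pi/3$, and further out they join the lines $\im z=\pm\delta$. If $\delta$ is small, then $\rho>0$ and Lemma \ref{decay} give $\re\theta\le-c|z|^{1/2}$ on the lips outside the disc $|z|<\epsilon$. Let $S:=X(I\mp e_{21})$ in the upper and lower parts of the lens, and $S:=X$ elsewhere.

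The global parametrix is $P\e^{-\theta\sigma_3/\hbar}$. In $|z|<\epsilon$ we use $(\zeta/z)^{\sigma_3/4}\Phi_{\rm Ai}(\zeta)$, where $\zeta=\hbar^{-2/3}f(z)$. Here $\Phi_{\rm Ai}$ is the usual Airy model solution, normalized by
\[
\Phi_{\rm Ai}(\zeta)\sim P(\zeta)\Big(I+\sum_{j\ge1}A_j\zeta^{-3j/2}\Big)\e^{-\frac23\zeta^{3/2}\sigma_3}.
\]
Let $T$ be $S$ multiplied on the right by the inverse of the parametrix. On the lips, the jump of $T$ is $I+O(\e^{-c|z|^{1/2}/\hbar})$. On $(\epsilon,a)$ it is $I+O(\e^{-c/\hbar})$, because $\theta>0$ on $(0,a]$. On $|z|=\epsilon$ it has a complete expansion in $\hbar$ starting with $I$, whose coefficients are meromorphic in the disc with a pole only at $0$. The small norm theorem \cite{DKMVZ}, \cite[Section 8]{KMVV} gives
\begin{equation}\label{Texp}
T(z)=I+\sum_{j=1}^{p-1}\hbar^jT_j(z)+O(\hbar^p/|z|),\qquad |z|\ge2\epsilon,\quad|z-a|\ge\epsilon,
\end{equation}
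where each $T_j$ is a polynomial in $1/z$ without constant term. The jumps are analytic away from $a$, so the expansion is uniform up to the contours and can be differentiated. As $\epsilon$ is arbitrarily small, \eqref{KX} gives
\begin{align}
\hbar K(-E,-E+\hbar s)&\to\frac{\sin(\pi\rho(E)s)}{\pi s}&&\text{locally uniformly in }E>0,\ s\in\R,\label{sine}\\
K(\lambda,\lambda)&=\frac{\e^{-2\theta(\lambda)/\hbar}}{8\pi\lambda}\,(1+O(\hbar))&&\text{locally uniformly in }\lambda>a.\label{tunnel}
\end{align}

\subsection{The correlators}

Put $M:=Xe_{11}X^{-1}$ and $W_1:=(X^{-1}\partial_zX)_{11}$. For $m\ge2$, let
\begin{equation}\label{cyclic}
W_m(z_1,\dots,z_m):=-\sum\frac{\tr M(z_{i_1})\cdots M(z_{i_m})}{(z_{i_1}-z_{i_2})\cdots(z_{i_m}-z_{i_1})}-\frac{\delta_{m,2}}{(z_1-z_2)^2},
\end{equation}
where the sum is over the $(m-1)!$ cyclic orderings. By Lemma \ref{A1}, the same formulas with $X_n$ in place of $X$ give the joint cumulants of $\sum_j(z-\xi_j)^{-1}-V_n'(z)/2$ in the ensemble \eqref{ensemble}. By \eqref{Rconv}, $W_m$ is their limit. In particular it is analytic at coinciding points.

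\begin{lemma}\label{laplace}
For any fixed $\hbar>0$ and $a>0$,
\[
\Cum\big(Z(\beta_1),\dots,Z(\beta_m)\big)=\frac1{(2\pi\ii)^m}\int_{\Gamma_1\times\dots\times\Gamma_m}W_m\prod_{i=1}^m\e^{\beta_iz_i}\dd z_i,
\]
where the $\Gamma_i$ are nested, positively oriented Hankel contours around $(-\infty,a]$, with horizontal ends at heights $\pm(i+1)$. The left side is the limit of the corresponding cumulants for the ensembles with $h_n=h/\hbar$.
\end{lemma}

\begin{proof}
The identity holds for finite $n$ by Cauchy's formula. The term $V_n'$ does not contribute, being entire of order less than one. On the ends of the contours, $X_n=R_nP_n\e^{-\theta_n\sigma_3}$. So the correlators are polynomially bounded uniformly in $n$, apart from the term $-\theta_n'$ for $m=1$, which is uniformly subexponential. By dominated convergence the right sides converge.

Consequently all moments of $Z(\beta)$ are bounded in $n$, for every $\beta>0$. The particles to the left of $-\ell$ contribute at most $\e^{-\beta\ell/2}Z(\beta/2)$ to $Z(\beta)$. Together with Theorem \ref{thm1}, this gives convergence in law and convergence of all joint moments.
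\end{proof}

\begin{lemma}\label{structure}
Away from the lens, the disc and $(0,a]$, there are expansions $W_m\sim\sum_j\hbar^jW_m^{[j]}$, with remainders that are polynomially bounded on the contours $\Gamma_i$. We have
\[
W_1^{[-1]}=-y(\kappa),\qquad W_2^{[0]}=\frac1{4\kappa_1\kappa_2(\kappa_1+\kappa_2)^2}.
\]
Every other nonzero coefficient has $j\ge0$ and, as a function of $\kappa_1$, lies in the linear span $\mathcal O$ of $\kappa_1^{-3},\kappa_1^{-5},\dots$.
\end{lemma}

\begin{proof}
In this region $X=TP\e^{-\theta\sigma_3/\hbar}$. By \eqref{Pfacts},
\[
M=\frac12\Big(I-\frac{T\Lambda T^{-1}}\kappa\Big),\qquad W_1=-\frac y\hbar-\frac{\tr(\Lambda T^{-1}\partial_zT)}{2\kappa}.
\]
Inserting \eqref{Texp} gives the expansions, the two explicit terms and the claim for $m=1$.

Let $m\ge3$. Adding a multiple of $I$ to $M(z_1)$ does not change \eqref{cyclic}, because
\[
\frac{z_p-z_q}{(z_p-z_1)(z_1-z_q)}=\frac1{z_1-z_q}-\frac1{z_1-z_p}
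\]
telescopes along a cycle. So the coefficients are odd rational functions of $\kappa_1$. For $m=2$ the same holds for $\widetilde W_2:=W_2+\frac12(z_1-z_2)^{-2}$, and hence for $W_2^{[j]}$ with $j\ge1$. These coefficients are regular at $\kappa_1=\kappa_i$, since $W_m$ is, and then at $\kappa_1=-\kappa_i$ by oddness. At infinity they are $O(\kappa_1^{-3})$, since the coefficients of $M(z_1)$ are $O(\kappa_1)$. Hence they lie in $\mathcal O$.
\end{proof}

\subsection{Loop equations and the genus expansion}

\begin{proposition}\label{identify}
For $2g-2+m>0$ we have $W_m^{[2g-2+m]}=\omega_{g,m}/\prod_i(2\kappa_i)$. All other coefficients vanish, except for $W_1^{[-1]}$ and $W_2^{[0]}$.
\end{proposition}

\begin{proof}
Set $\widetilde W_m:=W_m$ for $m\ne2$. Fix a set $I$ of $m\ge0$ distinct points with $|\im z_i|>1+10\epsilon$, and consider
\[
\mathcal L(z):=W_{m+2}(z,z,I)+\sum_{J\sqcup J'=I}\widetilde W_{|J|+1}(z,J)\,\widetilde W_{|J'|+1}(z,J').
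\]
By Lemma \ref{A2}, the finite $n$ version of $\mathcal L$ extends analytically to $|z|<5\epsilon$ once we add $(\varpi_n'/\varpi_n)W_{m+1}(z,I)$, a term which tends to zero with $1/n$. On both halves of the disc $|z|\le4\epsilon$, $X_n$ converges to $X$ uniformly with all derivatives. Indeed $X_n\Pi_{{\rm in},n}^{-1}$ is analytic and converges by \eqref{Rconv}, and $w_a=1$ there. Hence $\mathcal L$ is analytic in $|z|<4\epsilon$.

By Lemma \ref{structure}, the coefficients $\mathcal L^{[j]}$ of its expansion in $\hbar$ are even in $\kappa$. They are therefore meromorphic in $z$ in this disc, with a possible pole only at $0$. We claim that there is no pole.

Consider the annulus $2\epsilon<|z|<4\epsilon$. Inside the lens, $M$ and $W_1$ acquire additional terms of size
\[
|\e^{2\theta/\hbar}|\le\e^{-c|\im z|/\hbar}\le C_p\,\hbar^p|\im z|^{-p}.
\]
By Cauchy's estimates, for each $p$ there is a $p'$ such that the expansion of $\mathcal L$ holds on $|z|=3\epsilon$ with error $O(\hbar^p|\im z|^{-p'})$. The integral of $z^l(z^2-9\epsilon^2)^{p'}\mathcal L$ over this circle vanishes for all $l\ge0$. So does the same integral with $\mathcal L^{[j]}$, for $j<p$. This proves the claim.

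Now, for $j\ge0$,
\[
\mathcal L^{[j-1]}=-2y\,\widetilde W_{m+1}^{[j]}(z,I)+\big(\text{terms involving only coefficients of orders }0,\dots,j-1\big).
\]
Since $y$ has a simple zero at $\kappa=0$, the regularity of $\mathcal L^{[j-1]}$ determines $W_{m+1}^{[j]}$ up to $O(\kappa^{-1})$. This determines it uniquely in $\mathcal O$. By induction on $j$, the regularity conditions fix all the coefficients.

It remains to check that the functions in the statement satisfy these conditions. We have
\[
\widetilde W_2^{[0]}(z,z_i)=\frac{\omega_{0,2}(\kappa,\kappa_i)+\omega_{0,2}(-\kappa,\kappa_i)}{8\kappa\kappa_i},\qquad
W_2^{[0]}(z,z)=\frac{\omega_{0,2}(\kappa,-\kappa)}{4\kappa^2},
\]
and all other $\omega_{g,m}$ are even in each variable. Let $\mathcal B(s)$ be the bracket in \eqref{TR} for $\omega_{g,m+1}$. The regularity condition becomes
\[
\frac{y(\kappa)}\kappa\,\omega_{g,m+1}(\kappa,I)=\frac{\mathcal B(\kappa)}{4\kappa^2}+O(1),\qquad\kappa\to0.
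\]
For $\omega_{0,3}$, the product of the odd parts of the two factors $\omega_{0,2}$ has been absorbed in the $O(1)$. The condition says that $\omega_{g,m+1}$ is the principal part at $0$ of the even function $\mathcal B/(4\kappa y)$. This is exactly \eqref{TR}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}(1)]
Insert the expansion into Lemma \ref{laplace}. The term $-y/\hbar$ gives $Z_{0,1}/\hbar$, since $\theta'_\pm(-E)=\pm\ii\pi\rho(E)$. For the other terms we use
\[
\frac1{2\pi\ii}\int_\Gamma\e^{\beta z}\,\frac{\e^{-b\sqrt z}}{2\sqrt z}\,\dd z=\frac{\e^{-b^2/4\beta}}{2\sqrt{\pi\beta}},
\]
together with the definition of $V_{g,m}$ and the identity $(\kappa_1+\kappa_2)^{-2}=\int_0^\infty b\,\e^{-b(\kappa_1+\kappa_2)}\dd b$.
\end{proof}

\subsection{The ramp and the plateau}

\begin{proof}[Proof of Theorem \ref{thm3}(3)]
With all integrals over $(-\infty,a]$,
\[
\Var Z(\beta+\ii t/\hbar)=\E Z(2\beta)-\iint\e^{\beta(\lambda+\mu)}\cos\frac{t(\lambda-\mu)}\hbar\,K(\lambda,\mu)^2\,\dd\lambda\,\dd\mu.
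\]
The operator with kernel $K$ lies between $0$ and $1$, so $\int K(\lambda,\mu)^2\dd\mu\le K(\lambda,\lambda)$. The measure $\hbar\,\e^{2\beta\lambda}K^2\dd\lambda\,\dd\mu$ thus has mass at most $\hbar\,\E Z(2\beta)$, which tends to $Z_{0,1}(2\beta)$.

By \eqref{sine}, the region $\{\lambda,\mu\in[-\ell,-1/\ell],\ |\lambda-\mu|\le\ell\hbar\}$ already carries the mass $Z_{0,1}(2\beta)$ in the limit $\hbar\to0$ followed by $\ell\to\infty$. Since $2\e^{\beta(\lambda+\mu)}\le\e^{2\beta\lambda}+\e^{2\beta\mu}$, its complement is negligible in the double integral. We conclude by \eqref{sine} and
\[
\int_\R\frac{\sin^2(\pi\rho s)}{\pi^2s^2}\cos(ts)\,\dd s=\Big(\rho-\frac{|t|}{2\pi}\Big)_+.\qedhere
\]
\end{proof}

\section{The position of the wall}

We write $K_a,\PP_a,\E_a$ for the objects with weight $w_a$. Let $b<a$. For finite $n$, the ensemble with wall $b$ is the ensemble with wall $a$ conditioned to have no eigenvalue above $b$. The same holds in the limit, and by \eqref{cocycle}
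\begin{equation}\label{gap}
\PP_a(\xi_0\le b)=\frac1{D(w_b,w_a)},\qquad 1+\Theta\le D(w_b,w_a)\le\e^\Theta,\qquad\Theta:=\int_b^aK_b(\lambda,\lambda)\,\dd\lambda.
\end{equation}
The two inequalities hold because $K_b$, as a limit of Christoffel--Darboux kernels, is positive semidefinite on all of $\R$.

\begin{proof}[Proof of Theorem \ref{thm4}]
By \eqref{Kright} and \eqref{gap}, for fixed $b$ the increasing function $a\mapsto D(w_b,w_a)$ is bounded if and only if $\int_1^\infty\e^{-2\theta}\dd z/z<\infty$.

Suppose that it is bounded. For $a<a'$, the total variation distance between the two processes is
\[
\PP_{a'}(\xi_0>a)=1-D(w_b,w_a)/D(w_b,w_{a'}),
\]
which tends to $0$ as $a\to\infty$. So the laws form a Cauchy family.

Suppose that it is unbounded. Then $\PP_a(\xi_0\le b)\to0$ for every $b$. For matrix ensembles with $a_n\to\infty$, fix $a>b$. The probability that no eigenvalue exceeds $b$ is at most the same probability conditioned on no eigenvalue exceeding $a$. By Theorem \ref{thm1}, the latter tends to $1/D(w_b,w_a)$, and we let $a\to\infty$.
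\end{proof}

\begin{lemma}\label{monotone}
For $0<b<b'<a$ and $\beta>0$,
\[
\E_aZ(\beta)-\E_bZ(\beta)\ge(\e^{\beta b'}-\e^{\beta b})\,\PP_a(\xi_0>b').
\]
\end{lemma}

\begin{proof}
Work at finite $n$, with the same $V_n,N_n,L_n$ for both walls. By the extremal property of Christoffel functions, $K_{n,a}(\lambda,\lambda)\le K_{n,b}(\lambda,\lambda)$. Both ensembles have $N_n$ particles. So the one-point density lost on $(-L_n,b]$ when the wall moves from $b$ to $a$ has the same mass as the density gained on $(b,a]$. The difference of the two expectations is therefore at least
\[
\int_b^a(\e^{\beta\lambda}-\e^{\beta b})K_{n,a}(\lambda,\lambda)\varpi_n(\lambda)\,\dd\lambda.
\]
We pass to the limit by Lemma \ref{laplace} and Theorem \ref{thm1}, and use $\int_{b'}^aK_a(\lambda,\lambda)\dd\lambda\ge\PP_a(\xi_0>b')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}(2)]
Let $a\ge a_*$ and fix $0<b<b'<a_*$. Since $\theta(\lambda)\le C(a_*-\lambda)$ on $[b',a_*]$, equation \eqref{tunnel} for the wall $b'$ gives $\int_{b'}^aK_{b'}(\lambda,\lambda)\dd\lambda\ge c\hbar$. By \eqref{gap}, $\PP_a(\xi_0>b')\ge c\hbar$. Lemma \ref{monotone} now yields
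\[
\E_aZ(\beta)-\E_bZ(\beta)\ge c\hbar.
\]
As $\E_bZ(\beta)$ has the expansion \eqref{genus}, $\E_aZ(\beta)$ cannot have it.
\end{proof}

\appendix

\section{Correlators and loop equations for finite matrices}

We recall two known facts, with short proofs in the form needed above. We drop the index $n$, and write $\mu=w\varpi\e^{-V}$ and $\mathsf s(z):=\sum_j(z-\xi_j)^{-1}$.

\begin{lemma}[see \cite{BE,GGR}]\label{A1}
We have $\E\,\mathsf s(z)=(Y^{-1}\partial_zY)_{11}$. For $m\ge2$, the joint cumulant of $\mathsf s(z_1),\dots,\mathsf s(z_m)$ is given by \eqref{cyclic} with $M=Ye_{11}Y^{-1}$.
\end{lemma}

\begin{proof}
By the Christoffel--Darboux formula, the two sides of the first identity have the same jump. Both vanish at infinity, so they are equal.

Multiply $\mu(\xi)$ by $\exp(t/(z_0-\xi))$. Differentiation at $t=0$ inserts $\mathsf s(z_0)$ into a cumulant. The additive jump of $M$ is $-\mu Ye_{12}Y^{-1}$, and that of $(\partial_tY)Y^{-1}$ is $\mu Ye_{12}Y^{-1}/(z_0-\xi)$. Hence
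\[
(\partial_tY)Y^{-1}(z)=\frac{M(z_0)-M(z)}{z_0-z},\qquad\partial_tM(z)=\frac{[M(z_0),M(z)]}{z_0-z}.
\]
Since $\tr M^2=1$ and $\tr M\partial_zM=0$, the first formula gives the case $m=2$. The second formula inserts $M(z_0)$ at every position of a cycle, which is the induction step.
\end{proof}

\begin{lemma}\label{A2}
Suppose that $w=1$ on $[-6\epsilon,6\epsilon]$, and that $-L$ and the non-real points of $I=\{z_1,\dots,z_m\}$ lie outside the disc $|z|\le6\epsilon$. Let $W_m$ be the joint cumulants of $\hat{\mathsf s}:=\mathsf s-V'/2$, and define $\mathcal L$ from them as in Proposition \ref{identify}. Then $\mathcal L(z)+(\varpi'/\varpi)(z)\,W_{m+1}(z,I)$ extends analytically to $|z|<5\epsilon$.
\end{lemma}

\begin{proof}
Let $\E_t$ be the expectation for the weight $\mu_t(\xi):=\mu(\xi)\exp\sum_it_i/(z_i-\xi)$, with small $t_i$. For smooth $\varphi$ supported in $(-6\epsilon,6\epsilon)$, integration by parts gives
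\[
\E_t\Big[\sum_{j,l}\frac{\varphi(\xi_j)-\varphi(\xi_l)}{\xi_j-\xi_l}+\sum_j\varphi(\xi_j)(\log\mu_t)'(\xi_j)\Big]=0,
\]
where the diagonal terms mean $\varphi'(\xi_j)$. Take $\varphi(\xi)=\psi(\xi)/(z-\xi)$, with a cutoff $\psi$ equal to $1$ on $[-5\epsilon,5\epsilon]$. Modulo functions analytic in $|z|<5\epsilon$, the two sums are $\mathsf s(z)^2$ and $(\log\mu_t)'(z)\,\mathsf s(z)$. So
\[
\E_t\Big[\hat{\mathsf s}(z)^2+\Big(\frac{\varpi'(z)}{\varpi(z)}+\sum_i\frac{t_i}{(z-z_i)^2}\Big)\hat{\mathsf s}(z)\Big]
\]
is analytic in that disc. Differentiating once in each $t_i$ at $t=0$ gives the claim. The terms containing $(z-z_i)^{-2}$ are those produced by replacing $W_2$ with $\widetilde W_2$, up to an analytic term when $m=2$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AS} A. Altland and J. Sonner, Quantum chaos and the holographic principle, arXiv:2604.12784.
\bibitem{BE} M. Berg\`ere and B. Eynard, Determinantal formulae and loop equations, arXiv:0901.3273.
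\bibitem{BC} M. Bertola and M. Cafasso, The Kontsevich matrix integral: convergence to the Painlev\'e hierarchy and Stokes' phenomenon, \emph{Comm. Math. Phys.} 352 (2017).
\bibitem{BMP} E. Br\'ezin, E. Marinari and G. Parisi, A non-perturbative ambiguity free solution of a string model, \emph{Phys. Lett. B} 242 (1990).
\bibitem{CCR} M. Cafasso, T. Claeys and G. Ruzza, Airy kernel determinant solutions to the KdV equation and integro-differential Painlev\'e equations, \emph{Comm. Math. Phys.} 386 (2021).
\bibitem{CP} M. Cafasso and C. M. da Silva Pinheiro, Unitary ensembles with a critical edge point, their multiplicative statistics and the Korteweg-de-Vries hierarchy, arXiv:2504.20721.
\bibitem{Cl} T. Claeys, Pole-free solutions of the first Painlev\'e hierarchy and non-generic critical behavior for the KdV equation, \emph{Physica D} 241 (2012).
\bibitem{CIK} T. Claeys, A. Its and I. Krasovsky, Higher-order analogues of the Tracy--Widom distribution and the Painlev\'e II hierarchy, \emph{Comm. Pure Appl. Math.} 63 (2010).
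\bibitem{CV06} T. Claeys and M. Vanlessen, The existence of a real pole-free solution of the fourth order analogue of the Painlev\'e I equation, \emph{Nonlinearity} 20 (2007).
\bibitem{CV07} T. Claeys and M. Vanlessen, Universality of a double scaling limit near singular edge points in random matrix models, \emph{Comm. Math. Phys.} 273 (2007).
\bibitem{CEMR} S. Collier, L. Eberhardt, B. M\"uhlmann and V. A. Rodriguez, The Virasoro minimal string, \emph{SciPost Phys.} 16 (2024).
\bibitem{DJM} S. Dalley, C. V. Johnson and T. Morris, Multicritical complex matrix models and non-perturbative two-dimensional quantum gravity, \emph{Nucl. Phys. B} 368 (1992).
\bibitem{DKMVZ} P. Deift, T. Kriecherbauer, K. T.-R. McLaughlin, S. Venakides and X. Zhou, Strong asymptotics of orthogonal polynomials with respect to exponential weights, \emph{Comm. Pure Appl. Math.} 52 (1999).
\bibitem{Ey} B. Eynard, \emph{Counting Surfaces}, Birkh\"auser, 2016.
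\bibitem{EO1} B. Eynard and N. Orantin, Invariants of algebraic curves and topological expansion, \emph{Commun. Number Theory Phys.} 1 (2007).
\bibitem{EO2} B. Eynard and N. Orantin, Weil--Petersson volume of moduli spaces, Mirzakhani's recursion and matrix models, arXiv:0705.3600.
\bibitem{FIK} A. Fokas, A. Its and A. Kitaev, The isomonodromy approach to matrix models in 2D quantum gravity, \emph{Comm. Math. Phys.} 147 (1992).
\bibitem{GGR} M. Gisonni, T. Grava and G. Ruzza, Jacobi ensemble, Hurwitz numbers and Wilson polynomials, \emph{Lett. Math. Phys.} 111 (2021).
\bibitem{I I K S}\label{dummy}
\bibitem{IIKS} A. Its, A. Izergin, V. Korepin and N. Slavnov, Differential equations for quantum correlation functions, \emph{Internat. J. Modern Phys. B} 4 (1990).
\bibitem{J1} C. V. Johnson, Nonperturbative Jackiw--Teitelboim gravity, \emph{Phys. Rev. D} 101 (2020).
\bibitem{J2} C. V. Johnson, Quantum gravity microstates from Fredholm determinants, \emph{Phys. Rev. Lett.} 127 (2021).
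\bibitem{J3} C. V. Johnson, Consistency conditions for non-perturbative completions of JT gravity, arXiv:2112.00766.
\bibitem{JR} C. V. Johnson and J. Rodrigues, Non-perturbative data for Weil--Petersson volumes and intersection numbers using ordinary differential equations, arXiv:2601.03351.
\bibitem{KMVV} A. Kuijlaars, K. T.-R. McLaughlin, W. Van Assche and M. Vanlessen, The Riemann--Hilbert approach to strong asymptotics for orthogonal polynomials on $[-1,1]$, \emph{Adv. Math.} 188 (2004).
\bibitem{MM} K. T.-R. McLaughlin and P. Miller, The $\bar\partial$ steepest descent method and the asymptotic behavior of polynomials orthogonal on the unit circle with fixed and exponentially varying nonanalytic weights, \emph{Int. Math. Res. Pap.} (2006).
\bibitem{Mi} M. Mirzakhani, Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces, \emph{Invent. Math.} 167 (2007).
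\bibitem{OS} K. Okuyama and K. Sakai, JT gravity, KdV equations and macroscopic loop operators, \emph{JHEP} 01 (2020).
\bibitem{SSS} P. Saad, S. Shenker and D. Stanford, JT gravity as a matrix integral, arXiv:1903.11115.
\bibitem{SSYY} P. Saad, D. Stanford, Z. Yang and S. Yao, A convergent genus expansion for the plateau, arXiv:2210.11565.
\bibitem{So} A. Soshnikov, Determinantal random point fields, \emph{Russian Math. Surveys} 55 (2000).
\bibitem{Zh} X. Zhou, The Riemann--Hilbert problem and inverse scattering, \emph{SIAM J. Math. Anal.} 20 (1989).
\end{thebibliography}

\end{document}
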